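\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{expectation*}{Expectation}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\ff{\mathfrak{f}}
\newcommand\ol{\overline}
\newcommand\wh{\widehat}
\newcommand\id{\mathrm{id}}
\newcommand\gr{\mathrm{gr}}
\newcommand\cupf{{\cup}}
\newcommand\capf{{\cap}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
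\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Fukaya categories as matrix factorizations]{Wrapped Fukaya categories of affine varieties as matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth affine variety with a volume form $\Omega$, and let $U$ be the complement of a hypersurface $\{f=0\}$ such that $\Omega/f$ has logarithmic poles. We prove that the wrapped Fukaya category of $X$ is the category of graded matrix factorizations of a single central element of the wrapped Fukaya category of $U$. Every $X$ has such open subsets, which may be taken very affine, and a mirror to $U$ yields a Landau-Ginzburg mirror to $X$. The main step is a version of a conjecture of Gammage for homogeneous Landau-Ginzburg models. We also show that this conjecture is false in general.
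\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start from a smooth connected complex affine variety $X$, a volume form $\Omega$ on $X$ (that is, a nowhere vanishing algebraic form of top degree), and a nonzero regular function $f$. Write
\[
D=\{f=0\},\qquad U=X\setminus D.
\]
The symplectic geometry of $U$ is often far more accessible than that of $X$. Many proofs of homological mirror symmetry therefore rest on the following principle, due to Seidel \cite{Sei02} and Auroux \cite{Aur}.

\begin{expectation*}
The Fukaya category of $X$ is obtained from that of $U$ by a deformation counting holomorphic disks through $D$. If $U$ is mirror to $Y$, this count is a function $w$ on $Y$, and $X$ is mirror to the Landau-Ginzburg model $(Y,w)$.
\end{expectation*}

In practice one applies this to a chosen collection of Lagrangians in $U$. One must then argue, case by case, that the deformation converges, that it is determined by its leading term, and that the chosen Lagrangians generate. Gammage's calculation \cite{Gam} of the wrapped Fukaya categories of Berglund-H\"ubsch Milnor fibers is conditional on a conjectural form of the principle.

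We prove the principle for the entire wrapped Fukaya category under one algebro-geometric hypothesis. Call a volume form on a smooth variety {\em logarithmic} if it has at most simple poles along the boundary of one, equivalently every, normal crossings compactification.

\begin{theorem}\label{thm:main}
Suppose that $\Omega/f$ is logarithmic on $U$. Grade $X$ by $\Omega$ and $U$ by $\Omega/f$, and give $\cW(U)$ a second grading, the weight, by winding numbers of $f$. Then there are a class $w\in HH^0(\cW(U))$ of weight one and equivalences of dg categories
\[
\cW(X)\cong\MF^{\gr}(\cW(U),w),\qquad \cW(X)_{\ZZ/2}\cong\MF(\cW(U),w).
\]
\end{theorem}

The categories on the right are the graded and ungraded singularity categories of the derived zero locus of $w$; see Definition \ref{def:mf}. The class $w$ is the natural transformation from the monodromy to the identity for the Landau-Ginzburg model $(X\times\CC^\times,zf)$, whose sections over a disk are the disks in $X$ meeting $D$ once, at the origin. The theorem holds over any field, involves no completion, and allows $D$ to be singular.

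\begin{example}\label{ex:generic}
The theorem applies to {\em every} pair $(X,\Omega)$. Embed $X$ in $\CC^N$ and let $\ol X$ be a log resolution of its closure in $\PP^N$. Let $f$ be a general polynomial of degree $k$, or a product of $k$ general polynomials of degree one. By Bertini's theorem, the closure $\ol D$ and the boundary of $\ol X$ together have simple normal crossings, and $f$ has a pole of order at least $k$ along each boundary component. So for large $k$ the form $\Omega/f$ has simple poles along $\ol D$ and no others. In the second case $U$ is very affine once $k\geq N$. Thus $\cW(X)$ is always a category of matrix factorizations over the Fukaya category of a very affine variety.
\end{example}

\begin{example}\label{ex:bh}
Let $X\subset\CC^n$, $n\geq2$, be the Milnor fiber of an invertible polynomial with isolated singularity, let $\Omega$ be the residue form, and let $f=x_1\cdots x_n$. Then $U$ is a finite cover of a pair of pants and $\Omega/f$ is pulled back from a logarithmic form there. So the theorem covers the varieties studied in \cite{Gam}.
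\end{example}

\begin{corollary}\label{cor:mirror}
In the setting of Theorem \ref{thm:main}, suppose that $\cW(U)\cong\Coh(Y)$ for a separated scheme $Y$ of finite type over a perfect field. Then $w$ is a regular function on $Y$, and $\cW(X)_{\ZZ/2}\cong\MF(Y,w)$.
\end{corollary}

Such mirrors $Y$ are known, for instance, for many hypersurfaces in tori \cite{GS} and for log Calabi-Yau surfaces \cite{HK}.

For a general smooth $D$ we determine $w$ completely, so that $\cW(X)$ can be read off from $\cW(U)$ and its weights alone.

\begin{theorem}\label{thm:smooth}
Let $\dim X\geq2$ and let $f$ be a general polynomial of sufficiently large degree. Then $HH^0(\cW(U))$ is a polynomial ring on one generator of weight one, the class of the meridian of $D$, and Theorem \ref{thm:main} holds with $w$ equal to this generator.
\end{theorem}

\subsubsection*{Comparing with \cite{Gam}}
Let $t:M\to\CC$ be a Landau-Ginzburg model with general fiber $F$ and no nonzero critical value. It determines a natural transformation $s:\mu^{-1}\to\id$ on $\cW(F)$, where $\mu$ is the monodromy, and hence a central element $\tilde s$ of the Fukaya-Seidel category of $\mathring M=M\setminus t^{-1}(0)$. The conjecture of \cite[\S4.3]{Gam} is that, with 2-periodic coefficients,
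\begin{equation}\label{eq:conj}
\cW(M,t)\cong\MF(\cW(\mathring M,t),\tilde s).
\end{equation}
Through Kn\"orrer periodicity, this says that $\cW(M,t)$ is the category of coherent sheaves on the zero locus of $s$. The model case is Nadler's theorem \cite{Nad} on $(\CC^n,x_1\cdots x_n)$.

Proposition \ref{prop:false} shows that \eqref{eq:conj} fails in general, for two independent reasons, and that Theorem \ref{thm:main} fails without its hypothesis. For the following models, logarithmic poles rule out both kinds of failure.

\begin{definition}\label{def:lg}
A {\em homogeneous Landau-Ginzburg model} is a smooth connected affine variety $M$ with a $\CC^\times$-action and a nonzero function $t$ which is homogeneous of degree one. The action identifies $M\setminus t^{-1}(0)$ with $F\times\CC^\times$, where $F=t^{-1}(1)$. The model is {\em logarithmic} if $F$ is equipped with a logarithmic volume form $\Omega_F$ such that $\Omega_F\wedge dt$ extends to a volume form $\Omega_M$ on $M$.
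\end{definition}

\begin{theorem}\label{thm:lg}
Let $(M,t)$ be a logarithmic homogeneous Landau-Ginzburg model. Then $\mu\cong\id$, so that $s$ is a class $w\in HH^0(\cW(F))$, and the cap functor induces equivalences
\[
\cW(M,t)\cong\Coh(\cW(F)/w),\qquad \cW(M)\cong\MF(\cW(F),w).
\]
\end{theorem}

Critical points at infinity, which are the case left open in \cite{Gam}, are allowed here, and they are essential for our application. Theorem \ref{thm:lg} also treats affine $X$ with nontrivial canonical bundle. If $U$ has a logarithmic volume form whose divisor on $X$ is $-D$, one may take $M$ to be $K_X$ minus its zero section, with $F=U$.

\subsubsection*{Calculating the deformation}
To deduce Theorem \ref{thm:main} we take $M=X\times\CC^\times$ and $t=zf$, so that $F=U$. If $Y$ is mirror to $U$ and $i:Y_0\to Y$ is the derived zero locus of $w$, we are matching the two sequences
\begin{gather*}
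\cW(U)\xrightarrow{\ \cupf\ }\cW(M,t)\longrightarrow\cW(M)=\cW(X)_{\ZZ/2},\\
\Coh(Y)\xrightarrow{\ i^*\ }\Coh(Y_0)\longrightarrow\MF(Y,w).
\end{gather*}
In each, the third category is the quotient of the second by the image of the first. The Barr-Beck theorem describes only the subcategory generated by the image of $\cupf$, which is exactly the part we discard.

We recover the rest by completing along a natural transformation $\id\to[2]$ of $\cW(M,t)$. In \S\ref{sec:monad} we show that this completion changes neither the morphisms nor the objects of a smooth category whose morphism complexes are bounded below. Boundedness is proved in \S\ref{sec:geom}, by constructing a Liouville domain on which wrapping is an explicit combination of commuting flows.

\subsubsection*{Earlier work}
The closest results concern closed strings and compact $X$. Borman, Sheridan and Varolgunes \cite{BSV} exhibit quantum cohomology as a deformation of $SH^*(U)$; see also \cite{PS}. Our hypothesis is the analogue of their Hypothesis A, and the idea that such a hypothesis makes a filtration complete for degree reasons appears there. Borman, El Alami and Sheridan \cite{BES} construct a Maurer-Cartan element and use it to define a curved deformation of $\cW(U)$. For recent work on relative Fukaya categories as deformations, see \cite{Rab,vdK}. We know of no earlier general theorem recovering all of $\cW(X)$ from $\cW(U)$ and a potential.

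The potential $zf$ on $X\times\CC$ is used in \cite{AAK,Jef} to model the Fukaya category of $D$, and circle bundles are used in \cite{KPS} to express non-exact Floer theory in exact terms. The monads below are noncommutative divisors in the sense of Seidel \cite{Sei17}. Linearity of $\cW(U)$ over $SH^0(U)$ for log Calabi-Yau $U$ is due to Pomerleano \cite{Pom}.

\subsubsection*{Future directions}
When $D$ is singular we do not express $w$ in a basis of $SH^0(U)$. It should be the sum of the meridian classes of the components of $D$, as its interpretation by disk counts \cite[\S1.3]{AA} suggests. In particular we do not identify $w$ with the transpose polynomial in Example \ref{ex:bh}. We also leave open the analogues of our theorems for compact $X$ and for nontrivial monodromy.

\subsubsection*{Conventions}
Categories are pretriangulated, idempotent complete dg categories over a field $\Bbbk$, and all operations on them are derived. Fukaya categories are $\ZZ$-graded by the given volume forms. We write $\mathcal C_{\ZZ/2}=\mathcal C\otimes\Bbbk[\beta^{\pm1}]$ with $\deg\beta=2$. Equivalences are $\Bbbk$-linear. An affine variety carries its standard Liouville structure \cite[\S4b]{Sei08}.

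\section{Symplectic and categorical background}

In \S\ref{sec:floer} we state the results from Floer theory on which we rely. In \S\ref{sec:mf} we define matrix factorizations of a central element.

\subsection{Wrapped Fukaya categories}\label{sec:floer}
Let $\wh M$ be a Liouville manifold and $F\subset\partial_\infty\wh M$ a Liouville hypersurface with skeleton $\ff$, both Weinstein up to deformation. The cup functor $\cupf:\cW(F)\to\cW(\wh M,F)$ takes the product of a Lagrangian with an arc around the stop. Both categories and this functor are invariant under deformation of the pair. We denote the right adjoint of $\cupf$ on module categories by $\capf$.

\begin{theorem}[\cite{GPS1,GPS2}]\label{thm:gps}
\leavevmode
\begin{enumerate}
\item We have $\cW(\wh M,F)\cong\cW(\wh M,\ff)$. If $(K_T)_{T\geq0}$ is an isotopy of $K$ whose boundary follows the Reeb flow of a contact form on $\partial_\infty\wh M\setminus\ff$ for all time, then $H^*\Hom(K,L)=\varinjlim HF^*(K_T,L)$.
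\item The category $\cW(\wh M,F)$ is smooth and generated by finitely many Lagrangian disks.
\item The category $\cW(\wh M)$ is the quotient of $\cW(\wh M,F)$ by the image of $\cupf$.
\item The wrapped category of a product of Weinstein manifolds is the tensor product of their wrapped categories.
\end{enumerate}
\end{theorem}

See \cite{GPS2}: Corollary 3.9 and Lemma 2.2 for (1), Theorem 1.13 and Corollary 1.19 for (2), Theorem 1.20 for (3), and Theorem 1.5 and Corollary 1.18 for (4).

\begin{theorem}[{\cite[Theorem 1.3]{Syl}}]\label{thm:sylvan}
Suppose that the positive Reeb pushoff of $F$ is isotopic to the negative pushoff through Liouville hypersurfaces disjoint from $F$. Then $\cupf$ is spherical. In particular $\capf$ preserves perfect modules, and there are exact triangles of functors
\[
\mu^{-1}\xrightarrow{\ s\ }\id\to\capf\cupf,\qquad \cupf\capf\to\id\to\sigma,
\]
where $\mu$ and $\sigma^{-1}$ are the autoequivalences of $\cW(F)$ and $\cW(\wh M,F)$ obtained by moving $F$ around the resulting loop.
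\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Gan}, \cite{CDGG}, \cite[Theorem 1.1]{GP}}]\label{thm:hh}
Let $U$ be the complement of a simple normal crossings divisor $\Delta_1\cup\dots\cup\Delta_m$ in a smooth projective variety, with some positive combination of the $\Delta_i$ ample. Grade $U$ by a volume form vanishing to order $a_i$ along $\Delta_i$. Then $HH^*(\cW(U))\cong SH^*(U)$, and a spectral sequence with first page
\[
\bigoplus_{v\in\ZZ_{\geq0}^m}H^{*-2\sum(a_i+1)v_i}(S_v)
\]
converges to this group. Here $S_v$ is the normal torus bundle of the open stratum indexed by the support of $v$. The spectral sequence is graded by $H_1(U)$, the summand $v$ lying in the corresponding combination of meridians.
\end{theorem}

In particular, $HH^{<0}(\cW(U))=0$ if the volume form is logarithmic.

\subsubsection*{Phases}
Let $\wh M$ have real dimension $2d$. A grading provides a squared phase function $e^{2\pi i\vartheta}$ on its Lagrangian Grassmannian bundle, and a graded Lagrangian $K$ carries a real lift $\vartheta_K$. By \cite[\S2d]{Sei00}, a transverse intersection point $x$, as a generator of $CF^*(K,L)$, satisfies
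\begin{equation}\label{eq:degree}
\vartheta_L(x)-\vartheta_K(x)<\deg x<\vartheta_L(x)-\vartheta_K(x)+d.
\end{equation}
The {\em rotation} of a path of Lagrangian subspaces is the total change of $\vartheta$ along it. It is additive and invariant under homotopy with fixed endpoints.

\begin{lemma}\label{lem:rotation}
Transport two Lagrangian subspaces of $T_x\wh M$ by the same symplectic isotopy. The rotations of the resulting paths differ by at most $d$.
\end{lemma}
\begin{proof}
By continuity we may assume the subspaces transverse. Then the degree of their intersection is constant along the isotopy, and \eqref{eq:degree} applies.
\end{proof}

\subsubsection*{Weights}
Given a map $\wh M\to S^1$, we may decorate a brane with a lift of this map to $\RR$. The generating disks admit such lifts, and intersection points of decorated branes have integer {\em weights}. Holomorphic polygons respect weights, and isotopies transport the lifts just as they transport $\vartheta_K$. The constructions above therefore carry weights along with degrees.

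\subsection{Matrix factorizations}\label{sec:mf}
To treat the graded and ungraded statements together, let $\Gamma$ be either $\ZZ$ or $0$, and give all algebras and modules an additional weight grading by $\Gamma$. We write $\langle1\rangle$ for the weight shift, and $\Hom$ and $HH^*$ for the direct sums over all weights. A complex {\em lies in degrees $\geq a$} if its cohomology in lower degrees vanishes in every weight. It is {\em bounded below} if this holds for some $a$.

\begin{lemma}\label{lem:koszul}
Let $B$ be a dg algebra with $HH^{<0}(B)=0$, and let $w\in HH^0(B)$ have weight one. Then $R=\Cone(w:B\langle-1\rangle\to B)$ has a structure of algebra in $B$-bimodules with unit the canonical map $B\to R$, and this structure is unique up to isomorphism.
\end{lemma}
\begin{proof}
The commutative ring $HH^0(B)$ is the connective cover of the $E_2$-algebra of Hochschild cochains. Hence there is a monoidal functor from complexes of $\Bbbk[w]$-modules to $B$-bimodules. It takes the algebra $\Bbbk[w]/(w)$ to an algebra of the required kind.

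For uniqueness, construct algebra structures with the given unit one arity at a time, as in \cite[\S4.1.6]{Lur}. Let $\ol R=B[1]\langle-1\rangle$ be the cone of the unit. Once the operations of arity less than $n\geq2$ are fixed, the space of choices in arity $n$ is empty or a torsor over the space of bimodule maps $\ol R^{\otimes_Bn}[n-2]\to R$. The homotopy groups of this space are weight spaces of $HH^j(B,R)$ with $j\leq2-2n\leq-2$. They vanish, since $HH^j(B)=HH^{j+1}(B)=0$ for such $j$.
\end{proof}

\begin{definition}\label{def:mf}
Let $\mathcal C=\Perf B$, with $B$, $w$ and $R$ as in Lemma \ref{lem:koszul}. We write $\Coh(\mathcal C/w)$ for the category of $R$-modules which are perfect over $B$. Its quotient by $\Perf R$ is denoted $\MF^{\gr}(\mathcal C,w)$ if $\Gamma=\ZZ$, and $\MF(\mathcal C,w)$ if $\Gamma=0$.
\end{definition}

\begin{example}\label{ex:scheme}
Let $\mathcal C=\Coh(Y)$, with $Y$ separated of finite type over a perfect field. Grothendieck duality gives $HH^*(\mathcal C)\cong\operatorname{Ext}^*_{Y\times Y}(\cO_\Delta,\cO_\Delta)$ \cite[Appendix B]{Pre}, so $HH^{<0}=0$ and $HH^0=\cO(Y)$. Let $i:Y_0\to Y$ be the derived zero locus of $w$. By uniqueness in Lemma \ref{lem:koszul}, $R$ is the monad $i_*i^*$. Thus $\Coh(\mathcal C/w)=\Coh(Y_0)$, and
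\[
\MF(\mathcal C,w)=\Coh(Y_0)/\langle i^*\Coh(Y)\rangle.
\]
This is the usual category $\MF(Y,w)$ of coherent matrix factorizations, in its presentation as a relative singularity category \cite{Orl,EP,Pre}.
\end{example}

\section{Geometry of a homogeneous Landau-Ginzburg model}\label{sec:geom}

Fix a logarithmic homogeneous model $(M,t)$ of complex dimension $d$. In this section we construct its Liouville pair and prove that its wrapped Floer cohomology is bounded below.

\subsection{A compactification}

\begin{lemma}\label{lem:compact}
There is a smooth projective $\CC^\times$-equivariant compactification $\ol M$ of $M$ with the following properties.
\begin{enumerate}
\item The function $t$ extends to $\ol M\to\PP^1$, and the preimage of $\PP^1\setminus0$ is equivariantly a product $\ol F\times(\PP^1\setminus0)$ extending $F\times\CC^\times$.
\item The complement of $M$ is a simple normal crossings divisor with components $\Delta_0=\ol F\times\{\infty\}$ and $\Delta_1,\dots,\Delta_m$, and $\sum\kappa_i\Delta_i$ is ample for some $\kappa_i>0$.
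\item For $i\geq1$, the order $a_i$ of $\Omega_M$ along $\Delta_i$ is at least $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Glue $M$ to $F\times(\PP^1\setminus0)$ along $F\times\CC^\times$ to get a smooth variety $M'$ over $\PP^1$. Choose homogeneous generators of $\cO(M)$. On $F\times\CC^\times$ each is a power of $t$ times a function on $F$, and these functions generate $\cO(F)$. So the generators give an equivariant closed embedding of $M'$ in a sum $E$ of line bundles over $\PP^1$.

Take the closure of $M'$ in $\PP(E\oplus\cO)$ and apply functorial log resolution \cite[Chapter 3]{Kol} to it and its divisor at infinity. This does not alter $M'$, and it commutes with smooth morphisms. Hence it is equivariant and preserves the product structure over $\PP^1\setminus0$. The divisor at infinity of $\PP(E\oplus\cO)$ is ample over $\PP^1$. Adding a large multiple of $\Delta_0$ to its pullback and subtracting a small exceptional divisor gives (2).

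For (3), write $\Omega_M=t\cdot(\Omega_F\wedge dt/t)$. The second factor is logarithmic on $F\times\CC^\times$, so it has at most simple poles on $\ol M$. The first has no pole along $\Delta_i$ for $i\geq1$.
\end{proof}

\subsection{Collars}\label{sec:collars}
We want exactly commuting circle actions around the $\Delta_i$. These are usually obtained by deforming the symplectic form \cite{McL}. Since we must also keep track of $t$, we instead attach collars to the outside of $M$. The construction combines the potential of Carlson and Griffiths \cite{CG}, the ``radius zero'' boundary of \cite{FP}, and the outer collars of \cite{FOOO}.

Let $s_i$ be the canonical section of $\cO(\Delta_i)$. Choose $S^1$-invariant Hermitian metrics on these bundles, with curvature forms $\Theta_i$, such that $\sum\kappa_i\Theta_i$ is K\"ahler and the metric on $\cO(\Delta_0)$ is pulled back from the Fubini-Study metric on $\PP^1$. Fix $0<\delta<\kappa_0$ so that $\sum(\kappa_i-r_i)\Theta_i$ is K\"ahler for all constants $|r_i|\leq\delta$. Rescale the metrics so that $\ell_i:=-\log|s_i|>1/\delta$ everywhere.

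Let $S\to\ol M$ be the fiber product of the unit circle bundles, with points $(x,u_0,\dots,u_m)$. Let $\xi_i$ generate the clockwise rotation of $u_i$, and let $\alpha_i$ be the Chern connection form, normalized by $\alpha_i(\xi_i)=1$. Then $d\alpha_i=\Theta_i$, and $s_i/|s_i|$ pulls $\alpha_i$ back to $d^c\ell_i=-d\ell_i\circ J$. Put $e(r)=\exp(-1/r)$ for $r>0$ and $e(r)=0$ for $r\leq0$.

\begin{definition}
The {\em collared model} of $M$ is
\[
M^+=\{(x,u,r)\in S\times\RR^{m+1}\mid s_i(x)=e(r_i)u_i\text{ for all }i,\ \ r_i>-\delta\text{ for }i\geq1\},
\]
with the one-form $\lambda=\sum p_i\alpha_i$, where $p_i=\kappa_i-r_i$. Its {\em $i$th collar} is $\{r_i\leq0\}$. The same formulas on $\ol F$, omitting $i=0$, define $(F^+,\lambda_F)$.
\end{definition}

\begin{lemma}\label{lem:collar}
The space $M^+$ is a manifold and $d\lambda$ is symplectic. Let $Z$ be the Liouville field.
\begin{enumerate}
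\item The locus where all $r_i>0$ is $M$. There $\lambda=d^c\phi$, with $\phi=\sum(\kappa_i\ell_i-\log\ell_i)$ strictly plurisubharmonic.
\item On the $i$th collar, $\xi_i$ is the Hamiltonian vector field of $p_i$, and $Zp_i=p_i$.
\item The zeroth collar is $F^+\times S^1_\tau\times[\kappa_0,\infty)_{p_0}$, with $\lambda=\lambda_F+p_0\,d\tau$. The circle $S^1\subset\CC^\times$ acts on $M^+$ preserving $\lambda$ and all $p_i$. On this collar it acts by translating $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a point and let $I=\{i\mid r_i\leq0\}$. Then $x$ lies in $\Delta_I=\bigcap_{i\in I}\Delta_i$ and in no other component. For $j\notin I$, the $j$th equation says that $u_j=s_j/|s_j|$ and $r_j=1/\ell_j<\delta$. For $i\in I$, the linearized equation is $ds_i=0$, and these equations are independent. So $M^+$ is a manifold. Its tangent space is an extension of $T_x\Delta_I$ by the span of $\xi_i$ and $\partial_{r_i}$ for $i\in I$, and on it
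\[
d\lambda=\sum_{i=0}^mp_i\Theta_i+\sum_{j\notin I}r_j^2\,d\ell_j\wedge d^c\ell_j+\sum_{i\in I}dp_i\wedge\alpha_i.
\]
The first two sums are pulled back from $T_x\Delta_I$, where they give a positive $(1,1)$-form. No lower bound on $r_0$ is needed for this, because $\Theta_0$ vanishes on $\Delta_0$. Thus $d\lambda$ is nondegenerate. For $i\in I$ we have $\iota_{\xi_i}d\lambda=-dp_i$, and therefore $Zp_i=\lambda(\xi_i)=p_i$. This proves (2), and the case $I=\emptyset$ gives (1).

Along $\Delta_0$ the coordinate $1/t$ trivializes the normal bundle, so we can write $u_0=e^{-i\tau}$ and $\alpha_0=d\tau$, where $\tau$ is the limit of $\arg t$. The circle action lifts to each $\cO(\Delta_i)$ so as to fix $s_i$. It fixes $\Delta_0$ pointwise. For $i\geq1$ it acts trivially on $\cO(\Delta_i)|_{\Delta_0}$, because $s_i$ is generically nonzero there. This proves (3).
\end{proof}

Let $b$ be a smooth function vanishing on $(-\infty,\delta/4]$, with $b'>0$ on $(\delta/4,\infty)$ and $b(\delta/2)=1$. Define subsets $M_0\subset M_1$ of $M^+$ by
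\[
M_0=\Big\{\sum_{i\geq0}b(p_i-\kappa_i)\leq1\Big\},\qquad M_1=\Big\{\sum_{i\geq1}b(p_i-\kappa_i)\leq1\Big\}.
\]
The set $M_0$ is compact, and by Lemma \ref{lem:collar}(2) it is a Liouville domain. Let $\wh M$ be its completion, and define $F_0\subset F^+$ and $\wh F$ in the same way. The set $M_1$ is the union of $M_0$ and $F_0\times S^1\times[\kappa_0,\infty)$. The backward Liouville flow carries each of its points into $M_0$, so we may regard $M_1$ as a subset of $\wh M$.

Shrink $F_0$ by the Liouville flow to a domain $F'$ on which all $r_i>-\delta/4$. Then $F'\times S^1\times\{\kappa_0+\delta/2\}$ lies in $\partial M_0$, with contact form $\lambda_F+(\kappa_0+\delta/2)d\tau$. Its slice $\tau=0$, the fiber of $t$ over $+\infty$, is a Liouville hypersurface. This is our model for the stop, and we set
\[
\cW(M,t)=\cW(\wh M,F').
\]

Up to this point we have used only $\kappa_i\geq0$ for $i\geq1$. Since in fact $\kappa_i>0$, the field $Z$ points out of $M$ along each face $r_i=0$. So $\phi$ has compact critical locus, and $\wh M$ is the completion of the Stein manifold $(M,\phi)$. The functions $\sum(\kappa_i\ell_i-c\log\ell_i)$, $0\leq c\leq1$, are exhausting and strictly plurisubharmonic, and they have no critical points in a fixed neighborhood of $\bigcup\Delta_i$. At $c=0$ we obtain the potential defining the standard Liouville structure. The same applies to $F$. Thus $\wh M$ and $\wh F$ are deformation equivalent to the standard Weinstein manifolds of $M$ and $F$.

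\subsection{A bound on degrees}
Grade $\wh M$ in the homotopy class determined by $\Omega_M$. The induced grading of the stop is that of $\Omega_F$.

\begin{lemma}\label{lem:turn}
For $i\geq1$, transporting a Lagrangian subspace on the $i$th collar by a full turn of $\xi_i$ gives a loop of rotation $-2(a_i+1)\leq0$.
\end{lemma}
\begin{proof}
The rotation is a locally constant integer, so we may compute it at $r_i=0$, over a general point of $\Delta_i$. Choose holomorphic coordinates $(\zeta,y)$ with $\Delta_i=\{\zeta=0\}$. Then $(r_i,\arg\zeta,y)$ extend to coordinates on $M^+$. Take the subspace $\RR\xi_i\oplus\Lambda$, with $\Lambda\subset T\Delta_i$ Lagrangian. Its orbit is a loop of Lagrangian subspaces of $\ker dr_i$. Push it to loops with the same property over the circles $r_i=c>0$, which lie in $M$.

Write $\Omega_M=\zeta^{a_i+1}g\,(d\zeta/\zeta)\wedge dy$ with $g$ nonvanishing. On $\ker dr_i$, the form $d\zeta/\zeta$ differs from $\sqrt{-1}\,d\arg\zeta$ by the differential of a function which is smooth across $\Delta_i$. So as $c\to0$, the values of $\zeta^{-a_i-1}\Omega_M$ on frames for our loops converge to a nonzero constant. The phase of $\Omega_M$ therefore winds as that of $\zeta^{a_i+1}$ does, and $\zeta$ turns once clockwise.
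\end{proof}

\begin{proposition}\label{prop:bounded}
All morphism complexes in $\cW(M,t)$ and in $\cW(F)$ are bounded below.
\end{proposition}
\begin{proof}
We treat $\cW(M,t)$. For $\cW(F)$, omit the index $0$ throughout.

{\em The wrapping Hamiltonian.}
Choose a smooth $\chi:S^1\to[0,1]$ vanishing only at $\tau=0$. Put $q_i=p_i$ for $i\geq1$. Put $q_0=\chi(\tau)p_0$ on the zeroth collar and $q_0=0$ elsewhere. On $\{q_i>\kappa_i\}$ the function $q_i$ is smooth and $Zq_i=q_i$. Its Hamiltonian flow on this set is complete and preserves every $q_j$. For $i\geq1$ it is the circle action $\xi_i$, and for $i=0$ it is the cotangent lift of the flow of $\chi\partial_\tau$.

The smooth function $\sum b(q_i-\kappa_i)$ on $M_1$ is at most $1$ on $M_0$, and it increases strictly along $Z$ wherever it is positive. So the hypersurface
\[
\Sigma=\Big\{\sum b(q_i-\kappa_i)=1\Big\}
\]
is transverse to $Z$ and meets each trajectory at most once. A trajectory leaving $\partial M_0$ misses $\Sigma$ exactly when it lies in the zeroth collar, has $\chi(\tau)=0$, and stays over $F_0$ forever. These are the trajectories through the skeleton $\ff$ of the stop. Hence $\Sigma\cong\partial_\infty\wh M\setminus\ff$.

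Define $G$ by $G|_\Sigma=1$ and $ZG=G$, and set $G=0$ on trajectories missing $\Sigma$. Note that $\{G\leq1\}\subset M_1$. Fix $c<1$ with $c(\kappa_i+\delta/4)>\kappa_i$ for all $i$. Let $x$ be a point with $c<G(x)\leq1$, and let $I=\{i\mid q_i(x)>\kappa_i\}$. Flowing forward to $\Sigma$ multiplies $q_i$ by $1/G$ for $i\in I$, and leaves the other $q_i$ below $\kappa_i+\delta/4$. So near $x$ we have
\begin{equation}\label{eq:G}
\sum_{i\in I}b(q_i/G-\kappa_i)=1.
\end{equation}
The functions $q_i$, $i\in I$, generate an action $\rho$ of $\RR^I$, and \eqref{eq:G} holds near the whole orbit of $x$. By the implicit function theorem, $G$ is there a function of these $q_i$ with nonnegative partial derivatives. In particular the Reeb flow of $\Sigma$, which is the Hamiltonian flow of $G$, is complete.

{\em Reduction to an estimate on rotations.}
Let $K$ and $L$ be branes disjoint from $\ff$ at infinity. After applying the Liouville flow we may assume they are cylindrical outside the interior of $M_0$. Their intersections $K^0$ and $L^0$ with $\{G\leq1\}$ are compact. Choose a smooth nondecreasing function $h$ vanishing near $[0,c]$, with $h'=1$ on $[1,\infty)$. Let $\psi_T$ be the flow of $h(G)$ and put $K_T=\psi_T(K)$. By Theorem \ref{thm:gps}(1), it suffices to bound the degrees in $HF^*(K_T,L)$ from below, uniformly in generic $T$.

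For generic $T$ the two Lagrangians are disjoint in $\{G\geq1\}$. Each intersection point is then of the form $x'=\psi_T(x)\in L^0$ with $x\in K^0$. The functions $\vartheta_K$ and $\vartheta_L$ are bounded on $K^0$ and $L^0$. Moreover $\vartheta_{K_T}(x')-\vartheta_K(x)$ is the rotation of $T_xK$ under the flow. We claim that this rotation has an upper bound independent of $x$ and $T$. Granting the claim, the proposition follows from \eqref{eq:degree} after a small compactly supported perturbation of $K_T$ to achieve transversality.

{\em The estimate.}
If $G(x)\leq c$, the flow is the identity near $x$. Otherwise, for $y$ near $x$ we have $\psi_T(y)=\rho_{Tv(y)}(y)$, where $v(y)\in\RR^I_{\geq0}$ depends only on the $q_i(y)$, $i\in I$. Since the $q_i$ commute, there is a Lagrangian subspace $\Lambda\subset T_x\wh M$ on which all $dq_i$, $i\in I$, vanish. By Lemma \ref{lem:rotation} we may replace $T_xK$ by $\Lambda$. On $\Lambda$ we have $d\psi_T=d\rho_{Tv(x)}$.

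Now deform the segment from $0$ to $Tv(x)$ in $\RR^I$ to a broken path along the coordinate directions, taking the direction $0$ first if $0\in I$. This does not change the rotation. We bound each leg separately.

The legs with $i\geq1$ lie in the orbit of $x'$ under the circle actions. They therefore lie in the fixed compact set $M_1\cap\{p_0\leq C\}$, where $C$ bounds $p_0$ on $K^0\cup L^0$. Each consists of some full turns, which contribute at most $0$ by Lemma \ref{lem:turn}, and a partial turn, whose contribution is bounded by compactness.

For the leg with $i=0$, use Lemma \ref{lem:rotation} again to replace $\Lambda$ by $\Lambda_F\oplus\RR\partial_{p_0}$, with $\Lambda_F\subset TF_0$ Lagrangian. In the coordinates of Lemma \ref{lem:collar}(3), the flow of $q_0$ keeps this subspace constant. It changes $\tau$ by less than $2\pi$, because $\chi(0)=0$, and $p_0\leq C$ at both endpoints. So the leg is homotopic, with fixed endpoints, to a path linear in $(\tau,p_0)$, and these linear paths belong to a compact family. Its rotation is therefore bounded.
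\end{proof}

\section{Fukaya categories from monads}\label{sec:monad}

We now turn the bound of the previous section into a description of $\cW(M,t)$.

\subsection{A monadicity criterion}
Let $A$ and $B$ be dg algebras, with weights as in \S\ref{sec:mf}. Let $\cupf:\Mod B\rightleftarrows\Mod A:\capf$ be an adjunction in which both functors preserve perfect modules. The monad $\capf\cupf$ is given by the algebra $R=\End_A(\cupf B)$, and $\capf$ lifts to
\[
\Phi=\Hom_A(\cupf B,-):\Mod A\to\Mod R.
\]

\begin{proposition}\label{prop:monadic}
Suppose that
\begin{enumerate}
\item $A$ and $B$ are bounded below, and $A$ is smooth;
\item $\Cone(\id\to\capf\cupf)\cong[1]\langle-1\rangle$;
\item $\sigma=\Cone(\cupf\capf\to\id)$ is an equivalence, and $\sigma A\cong A[2]$ up to a weight shift.
\end{enumerate}
Then $\Phi$ is an equivalence from $\Perf A$ to the category of $R$-modules which are perfect over $B$. It takes the subcategory generated by $\cupf(\Perf B)$ onto $\Perf R$.
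\end{proposition}
\begin{proof}
Since $\cupf B$ is perfect, $\Phi$ preserves colimits and has a fully faithful left adjoint. It therefore has a fully faithful right adjoint $\Psi$, so $\Phi\Psi\cong\id$. Note that $\Phi N=0$ if and only if $\capf N=0$.

The unit splits the map $\capf\cupf\capf\to\capf$. Consequently $\capf$ sends every map $N\to\sigma N$ to zero, and by (2),
\begin{equation}\label{eq:intertwine}
\capf\sigma\cong\capf[2]\langle-1\rangle.
\end{equation}
By (3), for every $A$-module $N$ and $j\in\ZZ$ we also have, ignoring weights,
\begin{equation}\label{eq:shift}
H^*(\sigma^{-j}N)=H^*\Hom_A(\sigma^jA,N)\cong H^{*-2j}(N).
\end{equation}

{\em Step 1: if $\capf N$ is perfect, there is a constant $c$ such that $\Hom_A(N,\Psi Q)$ lies in degrees $\geq a-c$ whenever the $R$-module $Q$ lies in degrees $\geq a$.}

The colimit of $N\to\sigma N\to\sigma^2N\to\cdots$ is killed by $\capf$, hence by $\Phi$. So the tower $V_j=\Hom_A(\sigma^jN,\Psi Q)$ has zero homotopy limit. By \eqref{eq:intertwine}, the cone of $V_{j+1}\to V_j$ is
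\[
\Hom_A(\cupf\capf\sigma^jN,\Psi Q)\cong\Hom_B(\capf N,Q)[-2j]\langle j\rangle.
\]
Since $\capf N$ is perfect, this lies in degrees $\geq a-c$ for all $j\geq0$, with $c$ depending only on $N$. The same bound then holds for each $\Cone(V_j\to V_0)$, and for the homotopy limit of these cones, which is $V_0$.

{\em Step 2: if $P$ is a bounded below $A$-module, then $P\to\Psi\Phi P$ is an isomorphism.}

The module $\Phi P$ is bounded below, since $\cupf B$ is perfect. By Step 1 with $N=A$, so is $\Psi\Phi P$. The cone $C$ of the unit is thus bounded below. It is killed by $\Phi$, so $C\cong\sigma C$. By \eqref{eq:shift} its cohomology is 2-periodic, and hence $C=0$.

It follows that $\Phi$ is fully faithful on $\Perf A$. Combining the two steps also gives the following: if $\capf N$ is perfect, there is a constant $c'$ such that
\begin{equation}\label{eq:hombound}
P\text{ in degrees}\geq a\quad\Longrightarrow\quad\Hom_A(N,P)\text{ in degrees}\geq a-c'.
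\end{equation}

{\em Step 3: if the $R$-module $Q$ is perfect over $B$, then $N=\Psi Q$ is perfect over $A$.}

The module $N$ is bounded below by Step 1, and $\capf N=Q$ is perfect. By \eqref{eq:hombound}, $N^\vee=\Hom_A(N,A)$ is bounded below. Consider the exact functor
\[
E(P)=\Cone\big(P\otimes_AN^\vee\to\Hom_A(N,P)\big),
\]
which vanishes on perfect modules. (It computes morphisms in the Calkin category of $A$; compare \cite{Efi}.) Because $A$ is smooth, $P\otimes_AN^\vee$ is obtained from $P\otimes_\Bbbk N^\vee$ by a finite sequence of shifts, cones and retracts which is independent of $P$. Together with \eqref{eq:hombound}, this gives a constant $c''$ such that $E(P)$ lies in degrees $\geq a-c''$ whenever $P$ lies in degrees $\geq a$.

The fiber of $\sigma^{-j-1}N\to\sigma^{-j}N$ is $\cupf\capf\sigma^{-j-1}N$, which is perfect by \eqref{eq:intertwine}. Hence $E(N)\cong E(\sigma^{-j}N)$ for all $j$. If $N$ lies in degrees $\geq a$, then by \eqref{eq:shift} this complex lies in degrees $\geq a+2j-c''$ for all $j$. So $E(N)=0$. The identity of $N$ therefore comes from $N\otimes_AN^\vee$, and so factors through a perfect module. Thus $N$ is perfect.

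Since $\Phi N\cong Q$, this proves essential surjectivity. The last assertion holds because $\Phi\cupf B=R$.
\end{proof}

\subsection{The Fukaya-Seidel category}\label{sec:fs}

\begin{proof}[Proof of Theorem \ref{thm:lg}]
The circle action on $\wh M$ moves the stop once around $F'\times S^1$ in the Reeb direction, so Theorem \ref{thm:sylvan} applies. A full turn is the identity of $\wh M$. Hence $\mu$ and $\sigma$ are induced by the identity maps of $\wh F$ and $\wh M$, and they can change only the decorations of a brane.

The form $\Omega_M$ is homogeneous of degree one, so a full turn adds $2$ to every phase. By \eqref{eq:degree} this means that $\sigma^{-1}K\cong K[-2]$. The form $\Omega_F$ is unchanged, so $\mu\cong\id$. (The normalization of this last shift is local near $F'\times S^1$. It may be checked on $(\CC,t)$, where $\capf\cupf=0$ and $s$ is an isomorphism.) Thus $s$ is a class $w\in HH^0(\cW(F))$.

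Using Theorem \ref{thm:gps}(2), write $\cW(M,t)=\Perf A$ and $\cW(F)=\Perf B$, where $A$ and $B$ are the endomorphism algebras of finite sums of disks. They are smooth, and they are bounded below by Proposition \ref{prop:bounded}. So Proposition \ref{prop:monadic} identifies $\cW(M,t)$ with the category of $R$-modules which are perfect over $B$.

As a bimodule with unit, $R$ is the cone of $w$. By Theorem \ref{thm:hh} we have $HH^{<0}(B)=0$, so $R$ is the algebra of Lemma \ref{lem:koszul}. This proves the first equivalence. The second follows on taking the quotient by $\Perf R$, by Theorem \ref{thm:gps}(3).
\end{proof}

\begin{remark}
The exact sequence $HH^0(B)\xrightarrow{w}HH^0(B)\to HH^0(B,R)$ gives a description of $w$ which does not mention the monodromy. It generates the ideal of central elements of $\cW(F)$ which induce the zero endomorphism of the cup functor.
\end{remark}

\subsection{Two counterexamples}

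\begin{proposition}\label{prop:false}
The equivalence \eqref{eq:conj} fails in each of the following cases:
\begin{enumerate}
\item $M=\CC$ and $t=x^k$, with $k\geq2$;
\item $M=\{xy+z^2=1\}\subset\CC^3$ and $t=x$.
\end{enumerate}
In case (2), the conclusion of Theorem \ref{thm:main} also fails for $X=M$ and $f=x$.
\end{proposition}
\begin{proof}
In case (1) the fiber consists of $k$ points, which the monodromy permutes cyclically. Distinct points are orthogonal in $\cW(F)$, so $s=0$ and $\tilde s=0$. The right side of \eqref{eq:conj} then contains $\cW(\CC^\times,x^k)$. In that category an arc ending at the puncture has an endomorphism algebra of infinite rank. The left side is the category of a disk with $k$ stops, that is, of perfect modules over the $A_{k-1}$ quiver, which is proper.

In case (2), $t$ has no critical points, and $\mathring M\cong\CC^\times_x\times\CC_z$. Because of the factor $\CC_z$, both $\cW(\mathring M,t)$ and $\cW(\mathring M)$ vanish, and so do their categories of matrix factorizations. But $M$ contains the exact Lagrangian sphere $\{y=\bar x,\ z\in\RR\}$, which is a nonzero object of both $\cW(M,t)$ and $\cW(M)$.
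\end{proof}

In the first example the cap functor is conservative, but the algebra structure on $\Cone(s)$ is not determined by $s$. So even the conservative case discussed in \cite[\S4.3]{Gam} needs an input such as Lemma \ref{lem:koszul}. In the second example the cap functor loses all information, and this is what Proposition \ref{prop:bounded} excludes.

\section{Deformations and mirror symmetry}

It remains to apply the preceding results to $X\times\CC^\times$.

\subsection{Restoring the divisor}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M=X\times\CC^\times_z$ and $t=zf$, with $\CC^\times$ scaling $z$. Projection to $X$ identifies $F$ with $U$, and
\[
(\Omega/f)\wedge dt=\Omega\wedge dz
\]
is a volume form on $M$. So $(M,t)$ is a logarithmic homogeneous model. Graded by $dz$, the wrapped category of $\CC^\times$ is $\Perf\Bbbk[\beta^{\pm1}]$, where the chord $\beta$ winds once around the origin and has degree $2$. By Theorem \ref{thm:gps}(4),
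\begin{equation}\label{eq:kunneth}
\cW(M)\cong\cW(X)\otimes\Bbbk[\beta^{\pm1}].
\end{equation}
The ungraded equivalence now follows from Theorem \ref{thm:lg}.

For the graded equivalence, introduce weights using the map $\arg z$. On the stop we have $\arg z=-\arg f$, so these induce the weights on $\cW(U)$ given by winding numbers of $f$. A full turn of the circle action adds $2\pi$ to each lift of $\arg z$. Hence $\mu$ and $\sigma$ each shift weights by one unit, and we fix the sign of the weight so that $\mu=\langle1\rangle$. Then $w$ has weight one.

The argument of \S\ref{sec:fs}, with $\Gamma=\ZZ$, identifies $\MF^{\gr}(\cW(U),w)$ with the category of weight-graded perfect modules over \eqref{eq:kunneth}. There $\cW(X)$ has weight zero and $\beta$ is invertible of weight $\pm1$. Passing to the weight zero part of a module therefore identifies this category with $\cW(X)$.
\end{proof}

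\begin{proof}[Proof of Corollary \ref{cor:mirror}]
Combine Theorem \ref{thm:main} with Example \ref{ex:scheme}.
\end{proof}

\subsection{The potential of a smooth divisor}
Let $\dim X\geq2$, and let $f$ be a general polynomial of large degree, as in Example \ref{ex:generic}. Then $\ol D\subset\ol X$ is smooth, connected and transverse to the boundary strata. Moreover $D$ contains a graded exact Lagrangian sphere $L_D$. Indeed, $f$ has a nondegenerate critical point, which gives a vanishing cycle in a nearby fiber, and that fiber is deformation equivalent to $D$.

\begin{lemma}\label{lem:kill}
For a suitable compactification of $M=X\times\CC^\times$, there is a nonzero object $L\in\cW(U)$ with $\cupf L=0$.
\end{lemma}
\begin{proof}
Let $\ol M$ be the blowup of $\ol X\times\PP^1_t$ along $\ol D\times\{0\}$, with $z=t/f$. The boundary of $M$ consists of $\Delta_0=\ol X\times\{\infty\}$, the proper transforms $\Delta_1$ of $\ol D\times\PP^1$ and $\Delta_2$ of $\ol X\times\{0\}$, and the preimages of the boundary components of $\ol X$. Note that $\Delta_1\cong\ol D\times\PP^1$ is disjoint from $\Delta_2$.

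Let $\Delta_X$ be the pullback of an ample divisor on $\ol X$ which is a positive combination of the boundary components. The exceptional divisor is linearly equivalent to $\Delta_0-\Delta_2$, so
\[
\Delta_X+(1-\epsilon)\Delta_0+\epsilon\Delta_2+\kappa_1\Delta_1
\]
is ample for small $\epsilon>0$ and all sufficiently small $\kappa_1\geq0$. For $\kappa_1>0$, the variety $\ol M$ has the properties in Lemma \ref{lem:compact}. The construction of \S\ref{sec:collars} gives a family of Liouville pairs down to $\kappa_1=0$. By deformation invariance we may work at $\kappa_1=0$.

Let $H=D\times\CC$ be the open stratum of $\Delta_1$, with collared model $H^+$. The hypersurface $\{r_1=0\}\subset M^+$ is a circle bundle over $H^+$. Since $p_1=0$ on it, it is invariant under $Z$, and $\lambda$ restricts to the pullback of the Liouville form of $H^+$. It therefore completes to a circle bundle over $\wh H$, which meets the stop of $\wh M$ in the preimage of the stop of $\wh H$. Taking preimages sends exact cylindrical Lagrangians in $\wh H$ to such Lagrangians in $\wh M$. It also preserves positivity of isotopies at infinity.

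Let $L\subset F^+$ be the preimage of $L_D$. It is a closed exact Lagrangian, and it is spin because it is a principal circle bundle over a sphere. By the computation in Lemma \ref{lem:turn} with $a_1=-1$, the phase of $\Omega/f$ along $L$ is homotopic to the pullback of the phase of its residue along $L_D$. So $L$ can be graded. It is a nonzero object, with endomorphism algebra $H^*(L)$. The object $\cupf L$ is represented by the preimage of $\cupf L_D\subset\wh H$.

On $\Delta_1=\ol D\times\PP^1$, interpolate linearly between each $\ell_i$, $i\neq0,1$, and the pullback of its restriction to $\ol D\times\{\infty\}$. The conditions imposed on the metrics in \S\ref{sec:collars} are convex and hold at both ends, and the zeroth collar does not change. This deforms $\wh H$, with its stop, to the product of $\wh D$ with a plane having one stop.

In the product, $\cupf L_D$ is the cylindrization of $L_D\times\gamma$, where the arc $\gamma$ has ends at angles $\eta$ and $2\pi-\eta$ for a small $\eta>0$. Moving both ends counterclockwise into the interval $(2\pi-\eta,2\pi)$, we can displace $\gamma$ from itself. So $\cupf L_D$ is displaced from itself by an isotopy which is positive at infinity and avoids the stop. This property is invariant under deformation of the pair, and it passes to the preimage $\cupf L$. The identity of $\cupf L$ is represented by the continuation element of such an isotopy, which lies in a Floer group with no generators. Hence $\cupf L=0$.
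\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The only pole of $\Omega/f$ on $\ol X$ is the simple pole along $\ol D$. So in degree zero, the first page in Theorem \ref{thm:hh} has one generator for each nonnegative multiple of the meridian of $D$, and no others. Thus each weight space of $HH^0(\cW(U))$ has dimension at most one, and the nonzero weights which occur all have the same sign.

Construct $w$ using the compactification of Lemma \ref{lem:kill}. The cone of $w$ on the object $L$ is $\capf\cupf L=0$, so $w$ acts invertibly on a nonzero object. Hence every power $w^j$ is nonzero, and it spans the space of weight $j$. We conclude that $HH^0(\cW(U))=\Bbbk[w]$, with $w$ a nonzero multiple of the meridian class. Rescaling $w$ does not change its cone, and so does not change its categories of matrix factorizations.
\end{proof}

\end{document}
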